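# Dynamical large deviations for the Coulomb gas in every dimension $d\ge 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the large deviation principle, with matching upper and lower bounds, for the empirical measure of $N$ Brownian particles in $\mathbb R^d$ with repulsive mean-field Coulomb interaction. It holds on path space, without cutoff, at every positive temperature and for every $d\ge2$. The proof establishes the $\Gamma$-convergence of the associated $N$-particle control problems. Its main ingredient is a maximal inequality: the Hardy–Littlewood maximal function of the electric field of a positive density $\mu$ is controlled in $L^2(\mu)$ by the field itself, with a constant independent of $\mu$.

## 1. Introduction

### 1.1 Setting

Fix $d\ge2$ and $T,\kappa>0$. Let $K(x)=\kappa x/(|S^{d-1}|\,|x|^d)$, so that $\operatorname{div}K=\kappa\delta_0$. We study

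$$dX^i_t=F^i(X_t)\,dt+dW^i_t,\qquad F^i(x)=\frac1N\sum_{j\ne i}K(x^i-x^j),\qquad X_0^i=x^i_N. \tag{1}$$

Any other positive diffusion constant reduces to this one by a time change. Put $\mathcal C=C([0,T];\mathbb R^d)$ and $L_N=\frac1N\sum_i\delta_{X^i}\in\mathcal P(\mathcal C)$. Spaces of probability measures carry the weak topology. We identify an absolutely continuous measure with its density.

Let $p_t$ be the centred Gaussian density with covariance $t\,\mathrm{Id}$. To treat all dimensions together we use the screened potential $G=\frac\kappa2\int_0^1p_s\,ds>0$. It has the Coulomb singularity at $0$, and

$$-\Delta G=\kappa(\delta_0-p_1),\qquad K=-\nabla G+K^\flat,\qquad \widehat G(\xi)=\kappa\frac{1-e^{-|\xi|^2/2}}{|\xi|^2}.$$

Here $K^\flat=K*p_1$ is bounded and Lipschitz. Define

$$\|\nu\|_*^2=(2\pi)^{-d}\int\widehat G\,|\widehat\nu|^2,\qquad H_N(x)=\frac1{2N^2}\sum_{i\ne j}G(x^i-x^j).$$

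The norm $\|\cdot\|_*$ is equivalent to that of $H^{-1}$, and $\|\nu\|_*^2=\iint G(x-y)\,d\nu\,d\nu$ for $\nu\ge0$.

The initial positions are deterministic, and we assume:

* **(A)** $\frac1N\sum_i\delta_{x^i_N}\to\gamma$ in $\mathcal P(\mathbb R^d)$, and $\sup_NH_N(x_N)<\infty$.
* **(B)** $\int_0^1\|\gamma*p_t\|_\infty\,dt<\infty$.

Condition (B) holds if $\gamma\in L^p$ with $p>d/2$. It also holds if $\gamma(B(x,r))\le Cr^\alpha$ with $\alpha>d-2$, which allows surface charges. Under (B), the function $G*\gamma$ is bounded, so almost every i.i.d. sample from $\gamma$ satisfies (A).

### 1.2 Results

A curve $(\mu_t)\in C([0,T];\mathcal P(\mathbb R^d))$ is *admissible* if $\mu_0=\gamma$, if $\mu_t$ has a density for a.e. $t$, and if its field $E_t=K*\mu_t$ satisfies

$$\int_0^T\Big(\|\mu_t\|_*^2+\int|E_t|^2\,d\mu_t\Big)dt<\infty. \tag{2}$$

Since $K\in L^1+L^\infty$, the integral defining $E_t$ converges absolutely almost everywhere.

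A triple $(X,u,W)$ on a filtered probability space is *admissible* if:

* $W$ is a Brownian motion for the filtration;
* $u$ is progressively measurable, with finite *cost* $\frac12\mathbb E\int_0^T|u_t|^2dt$;
* $X$ is continuous and adapted, the curve $\mu_t=\operatorname{Law}X_t$ is admissible, and
$$dX_t=(E_t(X_t)+u_t)\,dt+dW_t .$$

For $Q\in\mathcal P(\mathcal C)$, let $I(Q)$ be the infimum of the cost over admissible triples with $\operatorname{Law}X=Q$, where $\inf\emptyset=\infty$.

**Theorem 1.** *Assume (A) and (B). Then $I$ has compact sublevel sets, and for every Borel set $\mathcal B\subset\mathcal P(\mathcal C)$,*

$$-\inf_{\mathcal B^\circ}I\le\liminf_{N}\frac1N\log\mathbb P(L_N\in\mathcal B)\le\limsup_N\frac1N\log\mathbb P(L_N\in\mathcal B)\le-\inf_{\overline{\mathcal B}}I .$$

**Corollary 2.** *The curves $t\mapsto\frac1N\sum_i\delta_{X^i_t}$ satisfy the large deviation principle in $C([0,T];\mathcal P(\mathbb R^d))$ at speed $N$. The rate function is good and is infinite off the admissible curves. On them it is the Dawson–Gärtner action*

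$$J(\mu)=\inf\Big\{\frac12\int_0^T\!\!\int|v_t|^2d\mu_t\,dt\;:\;\partial_t\mu+\operatorname{div}\big(\mu(K*\mu+v)\big)=\tfrac12\Delta\mu\Big\}.$$

Let $Mf(x)=\sup_{r>0}\operatorname{avg}_{B(x,r)}|f|$, where averages are taken with respect to *Lebesgue* measure.

**Theorem 3.** *There is $C=C(d)$ such that for every $0\le\mu\in L^1\cap L^2(\mathbb R^d)$ and every $\lambda>0$, the field $E=K*\mu$ satisfies*

$$\mu\{ME>C\lambda\}\le\frac C\lambda\int(|E|-\lambda)_+\,d\mu. \tag{3}$$

*Consequently $\|ME\|_{L^p(\mu)}\le C(d,p)\|E\|_{L^p(\mu)}$ for $1<p<\infty$.*

### 1.3 Previous results and what is new

For regular interactions, the large deviation principle (LDP) is due to Dawson and Gärtner [DG]. Budhiraja, Dupuis and Fischer [BDF] gave a proof on path space by stochastic control. Hoeksema, Holding, Maurelli and Tse [HHMT] reached potentials less singular than the logarithm.

For logarithmic potentials, Fontbona [F] proved an upper and a partial lower bound on the line. Full LDPs are known for Dyson Brownian motion [GZ] and for stochastic vortices on the two-dimensional torus [CG]. Ji [J] recently proved an LDP for a two-dimensional Dean–Kawasaki equation with Coulomb interaction. That result concerns a stochastic PDE with a noise cutoff, and not the particle system.

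For stronger singularities, the best previous result I know is that of Hess-Childs [HC]. It treats periodic Riesz potentials $|x|^{-s}$ with $d\ge3$ and $0\le s<d-2$, so it excludes the Coulomb exponent $s=d-2$. It assumes $\gamma\in L^\infty$ and convergence of the initial energies. It gives a full LDP in the logarithmic case $s=0$. For $s>0$, the lower bound is proved only on a class of more regular paths.

For (1) in dimension three, the law of large numbers is known. See [BJW] for the time marginals on the torus, and [LLY, LL] for $\mathbb R^3$, where the path-space statement dates from November 2026.

Theorem 1 supplies both large deviation bounds at the Coulomb exponent, with no restriction on the paths in the lower bound. To my knowledge it is also the first full dynamical LDP for a mean-field system with a power-law singular potential. It needs only bounded initial energies, and $\gamma$ may be singular.

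The lower bound for $0<s<d-2$ is not settled here. Our proof uses a maximum principle that is not available for those kernels; compare [EN].

### 1.4 Method

We follow the scheme that Ascione, Castorina and Solombrino [ACS] used for a herding problem with Lipschitz forces. They couple the controlled particles synchronously to independent copies of the controlled McKean–Vlasov process. Together with lower semicontinuity, this gives $\Gamma$-convergence of the costs and convergence of their minima. We apply this scheme to the control problem whose value is the log-Laplace transform of $L_N$, in the compactness framework of [BDF].

The main obstacle is scaling. The limit equation is invariant under $\mu\mapsto\lambda^2\mu(\lambda^2t,\lambda x)$, which multiplies the cost by $\lambda^{2-d}$. For $d\ge3$, concentration at small scales is therefore cheap, and it is not clear that a path can be smoothed without increasing its cost. Theorem 3 shows that it can.

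Below, $C$ denotes a constant that may change from line to line, and $\|\sigma\|$ is the total variation of $\sigma$.

## 2. Proof of the maximal inequality

Step 1 below adapts the variational argument of Eiderman, Nazarov and Volberg [ENV]. That argument is also used by Dąbrowski and Tolsa [DT], whose estimates assume $\mu(B(x,r))\le\theta_0r^{d-1}$ and contain the error term $\theta_0^2\|\mu\|$. We have no such growth bound. We avoid it by also minimizing over a threshold, and by a Lipschitz truncation of the potential that keeps the charge positive.

By homogeneity, take $\kappa=1$. For a finite signed measure $\sigma$, put

$$T_r\sigma(x)=\int_{|x-y|>r}K(x-y)\,d\sigma(y),\qquad T_*\sigma=\sup_{r>0}|T_r\sigma|,\qquad \theta_\sigma(x)=\sup_{r>0}\frac{|\sigma|(B(x,r))}{r^{d-1}}.$$

We quote one result from Calderón–Zygmund theory.

**Theorem (Nazarov–Treil–Volberg).** *If $\rho$ is a finite positive measure with $\theta_\rho\le A$ and $T_*\rho\le A$ everywhere, then $\rho\{T_*\sigma>s\}\le C(d,A)\|\sigma\|/s$ for all finite signed measures $\sigma$ and all $s>0$.*

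This combines two theorems. The nonhomogeneous $T1$ theorem for antisymmetric kernels [NTV2] gives boundedness on $L^2(\rho)$, and [NTV1] deduces the weak-type bound for the maximal operator. See also [To, Chapters 2 and 9].

**Lemma 4.** *If $\rho$ is a finite positive measure with $|K*\rho|\le\Lambda$ Lebesgue-a.e., then $\rho\{M(K*\sigma)>s\}\le C(d,\Lambda)\|\sigma\|/s$.*

*Proof.* Split $\sigma$ at distance $2r$ from $x$. Use Fubini for the near part and $|\nabla K(y)|\le C|y|^{-d}$ for the far part. This gives

$$\operatorname{avg}_{B(x,r)}|K*\sigma-T_{2r}\sigma(x)|\le C\theta_\sigma(x). \tag{4}$$

Testing $\rho=\operatorname{div}(K*\rho)$ against a cutoff gives $\theta_\rho\le C\Lambda$. Then (4) gives $T_*\rho\le C\Lambda$, so the quoted theorem applies.

By (4) again, $M(K*\sigma)\le T_*\sigma+C\theta_\sigma$. Finally, Vitali's covering lemma and $\theta_\rho\le C\Lambda$ give $\rho\{\theta_\sigma>s\}\le C\Lambda\|\sigma\|/s$. ∎

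*Proof of Theorem 3.* The $L^p$ bound follows by integrating (3) against $\lambda^{p-1}d\lambda$. To prove (3), we may replace $\mu$ by $\mu/\lambda$ and assume $\lambda=1$.

We may also assume that $\mu$ is bounded with compact support. Indeed, let $\mu_n=\min(\mu,n)1_{B(0,n)}$ and $E_n=K*\mu_n$. Then $E_n\to E$ a.e. and in $L^1_{\rm loc}$, so $ME\le\liminf ME_n$. Moreover $|E_n|\le|K|*\mu$, which is in $L^1(\mu)$ because $\mu\in L^1\cap L^2$. So (3) passes to the limit by Fatou's lemma and dominated convergence.

Now $E$ is uniformly continuous and vanishes at infinity. The same is therefore true of $ME$. Fix any $\eta>\int(|E|-1)_+d\mu$.

**Step 1. There are signed measures $\sigma_0,\dots,\sigma_d$ with $\|\sigma_k\|\le\eta$ such that**

$$|E|\le4+\sum_{k=0}^d|K*\sigma_k|\quad\text{on }\mathbb R^d. \tag{5}$$

Let $v(s)$ equal $0$ for $s\le0$, $s^2/2$ for $0\le s\le1$, and $s-\frac12$ for $s\ge1$. This function is $C^1$, convex and nondecreasing, with $s-\frac12\le v(s)\le s_+$. Over densities $0\le\nu\le\mu$ and numbers $t\ge1$, minimize

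$$\mathcal J(\nu,t)=\int v(|K*\nu|-t)\,d\nu+\|\mu-\nu\|+\eta(t-1).$$

The set of such $\nu$ is weak-$*$ compact in $L^\infty$. On it, weak-$*$ convergence implies locally uniform convergence of $K*\nu$. Hence a minimizer $(\nu,t)$ exists. Since $\mathcal J(\mu,1)\le\eta$, we have $\|\mu-\nu\|\le\eta$ and $t\le2$.

Put $V(z)=v(|z|-t)$, a convex $C^1$ function on $\mathbb R^d$, and $f=\nabla V(K*\nu)$. The right derivative of $\mathcal J$ in $t$ is nonnegative, which says that

$$\int|f|\,d\nu\le\eta .$$

Next replace $\nu$ by $(1-s\varphi)\nu$, with $0\le\varphi\le1$, and differentiate at $s=0^+$. We get

$$\int\varphi\,\big(1-V(K*\nu)-U\big)\,d\nu\ge0,\qquad\text{where } U(y)=\int K(x-y)\cdot f(x)\,d\nu(x).$$

So the continuous function $V(K*\nu)+U$ is at most $1$ on $\operatorname{supp}\nu$. Off this support it is subharmonic, because $K*\nu$ and $U$ are harmonic there and $V$ is convex. It also vanishes at infinity. By the maximum principle, it is at most $1$ everywhere.

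Thus $|K*\nu|\le\frac52+V(K*\nu)\le\frac72+|U|$. This gives (5) with $\sigma_0=\mu-\nu$ and $\sigma_k=f_k\nu$.

**Step 2. Lipschitz truncation.** Let $g$ be the fundamental solution of $-\Delta$ and let $h=g*\mu$. Then $h$ is $C^1$ and superharmonic, $\nabla h=-E$, and $h(x)\ge-C_\mu\log(2+|x|)$. With $\Lambda=5\cdot2^{d+1}$, put

$$h_\Lambda(x)=\inf_y\{h(x+y)+\Lambda|y|\},\qquad \Omega=\{h_\Lambda<h\}.$$

The function $h_\Lambda\le h$ is finite and $\Lambda$-Lipschitz. It is superharmonic, being a continuous infimum of superharmonic functions. We claim that

$$ME\ge5\ \text{ on }\overline\Omega,\qquad ME\le C_1(d)\ \text{ off }\Omega. \tag{6}$$

Let $x\in\Omega$. There is $y$ with $h(x)-h(y)>\Lambda r$, where $r=|x-y|$. Since $h(y)\ge\operatorname{avg}_{B(y,r)}h$,

$$\Lambda r<2^d\operatorname{avg}_{B(x,2r)}|h-h(x)|\le2^{d+1}r\,ME(x).$$

The last step integrates $\nabla h$ along rays from $x$. By continuity of $ME$, the first half of (6) follows.

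Let $x\notin\Omega$ and $r>0$. The function $w(y)=r^{-1}(h(x+ry)-h(x))+4\Lambda$ is nonnegative and superharmonic on $B(0,4)$. Hence $\int_{B(0,4)}w\le Cw(0)=4C\Lambda$.

Testing against a cutoff shows that $m=1_{B(0,3)}(-\Delta w)$ has mass at most $C\Lambda$. Therefore $\|g*m\|_{W^{1,1}(B(0,3))}\le C\Lambda$. The difference $w-g*m$ is harmonic in $B(0,3)$, with $L^1$ norm at most $C\Lambda$. Interior estimates now give $\int_{B(0,1)}|\nabla w|\le C\Lambda$. This proves the second half of (6).

**Step 3. Conclusion.** By (6), $\overline\Omega$ is compact. Let $\rho=-\Delta h_\Lambda\ge0$. Then $\mu-\rho=-\Delta(h-h_\Lambda)$, and $h-h_\Lambda$ is supported in $\overline\Omega$. Consequently $\rho$ is finite, and $\mu-\rho$ is supported in $\overline\Omega$ with total mass zero. Also $K*(\mu-\rho)=-\nabla(h-h_\Lambda)$. Thus

$$\mu(\overline\Omega)=\rho(\overline\Omega),\qquad|K*\rho|=|\nabla h_\Lambda|\le\Lambda\ \text{ a.e.}$$

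By (5) and (6), $\sum_kM(K*\sigma_k)\ge1$ on $\overline\Omega$. Lemma 4 now gives

$$\mu\{ME>C_1\}\le\mu(\overline\Omega)=\rho(\overline\Omega)\le C\eta .$$

Letting $\eta$ decrease to $\int(|E|-1)_+d\mu$ proves (3). ∎

## 3. The limit control problem

We use Föllmer's entropy inequality (see [Le]). If $dY=b\,dt+dW$ in any Euclidean space, with $b$ progressively measurable, then

$$\operatorname{Ent}\big(\operatorname{Law}Y_t\,\big|\,(\operatorname{Law}Y_0)*p_t\big)\le\frac12\mathbb E\int_0^t|b_s|^2ds. \tag{7}$$

**Lemma 5.** *Every admissible triple satisfies $\mathbb E\int_0^T(ME_t)(X_t)^2\,dt<\infty$.*

*Proof.* By Theorem 3 and (2), it suffices to show that $\mu_t\in L^2$ for a.e. $t$. We pair a Fisher-type information with the force, as Li and Liu [LL] do for $d=3$.

Let $b_t=E_t(X_t)+u_t$ and $f_t=\mu_t*p_\eta$. By Itô's formula, $t\mapsto f_t$ is absolutely continuous in $L^2$, and

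$$\partial_tf=\tfrac12\Delta f-\operatorname{div}j,\qquad j_t=\mathbb E[b_t\,p_\eta(\cdot-X_t)]. \tag{8}$$

By Cauchy–Schwarz, $\int|j_t|^2/f_t\le\mathbb E|b_t|^2$. With $\beta(r)=(1+r)\log(1+r)-r\ge0$, we obtain

$$\frac d{dt}\int\beta(f)=-\frac12\int\frac{|\nabla f|^2}{1+f}+\int\frac{j\cdot\nabla f}{1+f}\le-\|\nabla\sqrt{1+f}\|_2^2+\mathbb E|b_t|^2 .$$

For $\tau>0$, Jensen's inequality gives $\int\beta(f_\tau)\le\int\beta(\mu_\tau)$. This is finite by (7), because $\gamma*p_\tau$ is bounded. Integrate over $[\tau,T]$ and let $\eta\to0$. It follows that $\nabla\sqrt{1+\mu_t}\in L^2$ for a.e. $t$.

Fix such a $t$ at which the integrand in (2) is finite, and drop it from the notation. The field $\widetilde E=-\nabla G*\mu=E-K^\flat*\mu$ lies in $L^2(dx)\cap L^2(\mu)$, and $\operatorname{div}\widetilde E=\kappa(\mu-p_1*\mu)$.

The function $\zeta=\min((\mu-1)_+,n)$ lies in $H^1\cap L^\infty$, so it is a valid test function. It satisfies $\zeta\le\mu$ and $|\nabla\zeta|\le2\sqrt{2\mu}\,|\nabla\sqrt{1+\mu}|$. Hence

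$$\kappa\int\zeta\mu\le\kappa\|p_1\|_\infty+2\sqrt2\,\|\nabla\sqrt{1+\mu}\|_2\,\|\widetilde E\|_{L^2(\mu)} .$$

Letting $n\to\infty$ gives $\mu\in L^2$. ∎

Call an admissible triple *regular* if its total drift $E_t(X_t)+u_t$ is bounded and there is a nonincreasing $\ell\in L^1(0,T)$, $\ell\ge1$, with

$$\|\mu_t\|_\infty+\|E_t\|_\infty^2+\|\nabla E_t\|_\infty\le\ell_t. \tag{9}$$

Note that (9) implies (2).

**Proposition 6 (approximation).** *For every admissible triple $(X,u,W)$ there are regular triples whose path laws converge to $\operatorname{Law}X$ and whose costs converge to its cost.*

*Proof.* Let $b_t=E_t(X_t)+u_t$ and $b^n=b1_{|b|\le n}$. Put $X^n=X_0+\int_0^\cdot b^n+W$ and $\mu_t^n=\operatorname{Law}X_t^n$. Take an independent Brownian motion $W'$, and for $0<\varepsilon<\min(1,T)$ put

$$Y_t=X^n_{(t-\varepsilon)_+}+W'_{t\wedge\varepsilon}.$$

Use the filtration $\mathcal F_{(t-\varepsilon)_+}\vee\sigma(W'_s:s\le t\wedge\varepsilon)$. In it, $Y$ is driven by the Brownian motion $W_{(t-\varepsilon)_+}+W'_{t\wedge\varepsilon}$ and has the bounded drift $b^n_{t-\varepsilon}1_{t>\varepsilon}$. Its marginal is $\gamma*p_t$ for $t\le\varepsilon$, and $\mu^n_{t-\varepsilon}*p_\varepsilon$ afterwards. Define its control to be its drift minus its own field evaluated at $Y_t$.

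*Regularity.* For $t\ge\varepsilon$, the quantities in (9) are bounded by a constant depending on $\varepsilon$. For $t\le\varepsilon$, the field is

$$K*\gamma*p_t=K^\flat*\gamma*p_t-\frac\kappa2\int_t^{t+1}\nabla(\gamma*p_s)\,ds .$$

Let $a(s)=\|\gamma*p_{s/2}\|_\infty$, which is in $L^1(0,2)$ by (B). We have $\|\nabla^k(\gamma*p_s)\|_\infty\le Cs^{-k/2}a(s)$ for $k=1,2$. Using Cauchy–Schwarz for the first term,

$$\|K*\gamma*p_t\|_\infty^2+\|\nabla(K*\gamma*p_t)\|_\infty\le C+C\int_t^2\frac{a(s)}s\,ds. \tag{10}$$

The right side is nonincreasing and integrable in $t$. The density is $\kappa^{-1}$ times the divergence of the field, so (9) holds.

*Cost.* By (10), the cost on $[0,\varepsilon]$ tends to $0$ with $\varepsilon$, uniformly in $n$. The remaining cost is

$$\frac12\mathbb E\int_0^{T-\varepsilon}\big|b^n_s-(K*p_\varepsilon*\mu^n_s)(X^n_s+W'_\varepsilon)\big|^2ds .$$

Since $K*p_\varepsilon$ is bounded and Lipschitz, this converges as $n\to\infty$ to

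$$\frac12\mathbb E\int_0^{T-\varepsilon}\big|b_s-(p_\varepsilon*E_s)(X_s+\sqrt\varepsilon\,\xi)\big|^2ds, \tag{11}$$

where $\xi$ is an independent standard Gaussian.

From $p_1(y+\xi)\le C(1+|\xi|)^{d+1}(1+|y|)^{-d-1}$ we get

$$|(p_\varepsilon*E_s)(x+\sqrt\varepsilon\,\xi)|\le C(1+|\xi|)^{d+1}ME_s(x).$$

The same kernel bound shows that $(p_\varepsilon*E_s)(x+\sqrt\varepsilon\,\xi)\to E_s(x)$ at every Lebesgue point of $E_s$, hence $\mu_s$-a.e. By Lemma 5 and dominated convergence, (11) tends to $\frac12\mathbb E\int_0^T|u_s|^2ds$ as $\varepsilon\to0$.

Finally, $Y\to X$ uniformly in probability as $n\to\infty$ and then $\varepsilon\to0$. A diagonal sequence has the required properties. ∎

The next proposition replaces the Lipschitz Gronwall estimate of [ACS]. It combines synchronous coupling with a continuum version of the modulated energy (see [S]).

**Proposition 7 (weak–strong uniqueness).** *Let $(\bar X,u,W)$ be regular and $(X,u,W)$ admissible, on the same filtered space, with $X_0=\bar X_0$. Then $X=\bar X$ almost surely.*

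*Proof.* Bars refer to $\bar X$, and $b,\bar b$ are the total drifts. Constants may depend on $\|\bar b\|_\infty$ and $\|\ell\|_1$. Put

$$Z=X-\bar X,\qquad D_t=\mu_t-\bar\mu_t,\qquad e_t=-\nabla G*D_t=E_t-\bar E_t-K^\flat*D_t,$$

$$z_t^2=\mathbb E|Z_t|^2,\qquad q_t^2=\mathbb E|e_t(X_t)|^2,\qquad y_t=\|D_t\|_*^2,\qquad S_t=\int_0^tq_s^2\,ds .$$

By (2) and (9), $y$ and $q^2$ are integrable. By Plancherel, $\|e\|_2^2\le Cy$ and $\|\nabla e\|_2\le C\|D\|_2$.

**Step 1. Trajectories.** We have

$$\dot Z=b-\bar b=e(X)+R,\qquad R=(K^\flat*D)(X)+\bar E(X)-\bar E(\bar X).$$

Since $K^\flat$ is Lipschitz, $(\mathbb E|R|^2)^{1/2}\le C\ell z$. Gronwall's lemma gives $z_t\le C\int_0^tq$. Because $t\ell_t\le\|\ell\|_1$, it follows that

$$\ell_tz_t^2\le Ct\ell_tS_t\le CS_t. \tag{12}$$

**Step 2. Energy.** Let $D^\eta=D*p_\eta$ and $e^\eta=e*p_{2\eta}$. Then $D^\eta_0=0$, and (8) gives

$$\frac d{dt}\|D^\eta\|_*^2+\kappa\|D^\eta\|_2^2=\kappa\langle p_1*D^\eta,D^\eta\rangle-2\mathbb E\big[b\cdot e^\eta(X)-\bar b\cdot e^\eta(\bar X)\big].$$

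The first term on the right is at most $Cy$. We integrate in time and let $\eta\to0$, using two facts.

* We have $|e^\eta|\le Me\le ME+C\sqrt\ell$. By Lemma 5, $e^\eta(X)\to e(X)$ in $L^2(dt\otimes\mathbb P)$.
* We have $\mathbb E|(e^\eta-e)(\bar X)|\le\sqrt\ell\,\|e^\eta-e\|_2$. This tends to $0$ for a.e. $t$ and is dominated by $C\sqrt{\ell y}\in L^1$.

In particular, $y$ is bounded and $\int_0^T\|D\|_2^2<\infty$. Substituting $b=\bar b+e(X)+R$ in the limit gives

$$y_t+\kappa\int_0^t\|D\|_2^2+2S_t\le C\int_0^t\Big(y+\ell zq+\mathbb E|e(X)-e(\bar X)|\Big). \tag{13}$$

**Step 3. The last term of (13).** For a.e. time, $e\in H^1$. The pointwise inequality for Sobolev functions (see [Ha]) gives, for $x,x'$ outside a null set,

$$|e(x)-e(x')|\le|x-x'|\,(m(x)+m(x')),\qquad m=CM(\nabla e),\qquad\|m\|_2\le C\|D\|_2 .$$

Let $O=\{\mu>2\ell\}$. On $O$ we have $\mu\le2|D|$. For $r>0$, separate the events $|Z|\le r$ and $|Z|>r$:

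$$\begin{aligned}\mathbb E|e(X)-e(\bar X)|&\le\mathbb E\big[|Z|\big(m(\bar X)+(m1_{O^c})(X)\big)\big]+r\,\mathbb E[(m1_O)(X)]\\&\qquad+\tfrac1r\,\mathbb E\big[|Z|\big(|e(X)|+|e(\bar X)|\big)\big]\\&\le C\sqrt\ell\,z\|D\|_2+Cr\|D\|_2^2+\tfrac Cr\,z\big(q+\sqrt{\ell y}\big).\end{aligned}$$

Fix $r$ small. By Young's inequality, the terms in $\|D\|_2$ and $q$ can be absorbed into the left side of (13). Using (12), we are left with

$$y_t+S_t\le C\int_0^t(\ell y+\ell^2z^2)\le C\int_0^t\ell\,(y+S).$$

By Gronwall's lemma, $S=0$. Then $z=0$ by (12). ∎

## 4. The controlled particle system

A *control* consists of a filtered probability space, a Brownian motion $(W^1,\dots,W^N)$ for it, and a progressively measurable $u=(u^1,\dots,u^N)$ with

$$c_N(u):=\frac1{2N}\sum_i\mathbb E\int_0^T|u^i_t|^2dt<\infty .$$

In this section $X$ solves $dX^i=(F^i(X)+u^i)\,dt+dW^i$ with $X_0=x_N$. We write $L_N^u$ for its empirical measure.

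The first lemma is a controlled version of the known energy estimate; see [LLY].

**Lemma 8.** *The solution exists on $[0,T]$ without collisions, and*

$$\sup_{t\le T}\mathbb E H_N(X_t)+\frac1N\sum_i\mathbb E\int_0^T|F^i(X_t)|^2dt\le C(1+c_N(u)). \tag{14}$$

*Proof.* The noise is additive, so the equation can be solved uniquely, path by path, as long as $H_N$ stays bounded. Away from collisions,

$$|N\nabla_iH_N+F^i|\le\|K^\flat\|_\infty,\qquad\sum_i\Delta_iH_N\le\kappa\|p_1\|_\infty .$$

By Itô's formula, the drift of $H_N(X_t)$ is at most $\frac1N\sum_i\big(-\frac12|F^i|^2+C|u^i|^2+C\big)$.

Stop when $H_N$ reaches $n$ and take expectations. Since $H_N\ge0$, the probability of stopping by time $T$ is $O(1/n)$. This gives global existence. Fatou's lemma and (A) then give (14). ∎

Thus $X$ is a fixed measurable function of $W+\int_0^\cdot u$. The Boué–Dupuis formula [BD, BuD] states that, for bounded measurable $\phi$ and on any such filtered space,

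$$-\log\mathbb Ee^{-\phi(W)}=\inf_u\mathbb E\Big[\frac12\int_0^T|u|^2+\phi\Big(W+\int_0^\cdot u\Big)\Big].$$

For $\Phi\in C_b(\mathcal P(\mathcal C))$, it yields

$$\mathcal V_N(\Phi):=-\frac1N\log\mathbb Ee^{-N\Phi(L_N)}=\inf_u\big\{c_N(u)+\mathbb E\Phi(L^u_N)\big\}. \tag{15}$$

We next show that the short-range force is small in probability. Put $k_\delta=|K|1_{B(0,\delta)}$, so that $\|k_\delta\|_1=\kappa\delta$, and let $s^i_\delta(x)=\frac1N\sum_{j\ne i}k_\delta(x^i-x^j)$.

**Lemma 9.** *Fix $c<\infty$. Uniformly over $N$ and over controls with $c_N(u)\le c$,*

$$\lim_{\delta\to0}\frac1N\sum_i\mathbb E\int_0^T1\wedge s^i_\delta(X_t)\,dt=0 .$$

*Proof.* Fix $t>0$ and let $P_0=\bigotimes_ip_t(\cdot-x_N^i)$. By (7), $\operatorname{Ent}(\operatorname{Law}X_t\,|\,P_0)\le Nc$. Define

$$A_i=\Big\{x:\frac1N\sum_{j<i}k_\delta(x^i-x^j)>\sqrt\delta\Big\}.$$

By Markov's inequality, $P_0(A_i\mid x^1,\dots,x^{i-1})\le\alpha:=\kappa\sqrt\delta\,\|p_t\|_\infty$. For $\alpha<1$, successive conditioning gives

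$$\int\exp\Big(\log(1/\alpha)\sum_i1_{A_i}\Big)dP_0\le2^N .$$

The variational inequality for relative entropy then yields

$$\frac1N\sum_i\mathbb P(X_t\in A_i)\le\frac{c+\log2}{\log(1/\alpha)} .$$

The same holds for the sums over $j>i$. Hence $\frac1N\sum_i\mathbb E[1\wedge s_\delta^i(X_t)]\to0$ uniformly, for each fixed $t>0$. Dominated convergence in $t$ finishes the proof. ∎

Put $A^i=\int_0^\cdot F^i(X_s)\,ds$ and $U^i=\int_0^\cdot u^i_s\,ds$. Let $\bar X^i$ be auxiliary continuous adapted processes such that the measures $\frac1N\sum_i\operatorname{Law}\bar X^i$ are tight; for instance $\bar X^i=0$. Define

$$\Theta_N=\frac1N\sum_i\delta_{(X^i,A^i,U^i,W^i,\bar X^i)}\in\mathcal P(\mathcal C^5).$$

We write $(X,A,U,W,\bar X)$ for the coordinates on $\mathcal C^5$, which carries its canonical filtration.

**Proposition 10 ($\Gamma$-liminf).** *Take controls with $\sup c_N(u)<\infty$ along a sequence $N\to\infty$. Then the laws of $\Theta_N$ are tight. If $\Theta_N\to\Theta$ in law along a subsequence, then almost surely $(X,\dot U,W)$ is admissible under $\Theta$. Along that subsequence,*

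$$\mathbb E\Big\langle\Theta,\frac12\int_0^T|\dot U|^2\Big\rangle\le\liminf c_N(u). \tag{16}$$

*Proof.* **Tightness and cost.** We have $X^i=x^i_N+A^i+U^i+W^i$. By (A), (14) and the compact embedding $H^1(0,T)\subset C[0,T]$, the mean measures $\mathbb E\Theta_N$ are tight. Hence so are the laws of $\Theta_N$.

The map $\omega\mapsto\int|\dot\omega|^2$, extended by $+\infty$ off $H^1$, is lower semicontinuous. This gives (16), and also $\mathbb E\langle\Theta,\int|\dot A|^2\rangle<\infty$. The relations $X=X_0+A+U+W$, $A_0=U_0=W_0=0$ and $X_0\sim\gamma$ hold in the limit.

**The noise.** Let $s<t$ and $\xi\in\mathbb R^d$. Let $\psi$ be a bounded continuous function of the five paths up to time $s$. The random variable

$$\big\langle\Theta_N,\ \psi\,\big(e^{\mathrm i\xi\cdot(W_t-W_s)}-e^{-|\xi|^2(t-s)/2}\big)\big\rangle$$

is an average of $N$ bounded, centred, uncorrelated terms. It therefore tends to $0$ in $L^2$. Using a countable determining family of $(s,t,\xi,\psi)$, we find that almost surely $W$ is a Brownian motion under $\Theta$ for the canonical filtration.

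**The marginals.** Let $\mu_t$ be the law of $X_t$ under $\Theta$. By (7), it has a density for all $t>0$. Moreover,

$$\frac1{N^2}\sum_{i,j}(G\wedge n)(X^i_t-X_t^j)\le2H_N(X_t)+\frac nN .$$

Letting $N\to\infty$ and then $n\to\infty$, and using (14), we get $\sup_t\mathbb E\|\mu_t\|_*^2<\infty$.

**The force.** Let $K_\delta(x)=K(x)\min(1,|x|/\delta)^d$, with $K_\delta(0)=0$. It is bounded and Lipschitz, and $|K-K_\delta|\le k_\delta$. Let $\chi_R$ be the projection onto the closed ball of radius $R$.

For $\vartheta\in\mathcal P(\mathcal C^5)$, let $\vartheta_t$ be its $X_t$-marginal and put $v_t=\chi_R\big((K_\delta*\vartheta_t)(X_t)\big)$. This is bounded, and jointly continuous in $\vartheta$ and the path. Hence the functionals

$$\Psi_1(\vartheta)=\Big\langle\vartheta,\int_0^T|v_t|^2dt\Big\rangle,\qquad\Psi_2(\vartheta)=\Big\langle\vartheta,\ 1\wedge\sup_t\Big|A_t-\int_0^tv_s\,ds\Big|\Big\rangle$$

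are bounded and continuous.

For $\vartheta=\Theta_N$ and along the $i$-th particle, $|v-\chi_R(F^i)|\le(2R)\wedge s^i_\delta$. Also $|F^i-\chi_R(F^i)|\le|F^i|^2/R$. Lemmas 8 and 9 therefore give, after $N\to\infty$,

$$\limsup_{\delta\to0}\mathbb E\Psi_1(\Theta)\le C,\qquad\limsup_{\delta\to0}\mathbb E\Psi_2(\Theta)\le C/R,$$

with $C$ independent of $R$.

As $\delta\to0$, we have $K_\delta*\mu_t\to E_t$ Lebesgue-a.e., hence $\mu_t$-a.e. So both bounds hold with $v_t=\chi_R(E_t(X_t))$. Now let $R\to\infty$. The first bound gives $\mathbb E\int_0^T\!\int|E_t|^2d\mu_t\,dt\le C$, which completes the proof of (2). The second then gives $A_t=\int_0^tE_s(X_s)\,ds$. Thus the triple is admissible. ∎

**Proposition 11 (recovery sequence).** *Given a regular triple with path law $Q$ and cost $c$, there are controls with $c_N(u)=c$ and $L_N^u\to Q$ in probability.*

*Proof.* Take $N$ independent copies $(\bar X^i,u^i,W^i)$ of the triple, with the product filtration. Relabel them by a permutation, depending only on their initial positions, that minimizes

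$$\frac1N\sum_i1\wedge|x^i_N-\bar X^i_0|.$$

The minimum is the Wasserstein distance, for the metric $1\wedge|x-y|$, between two empirical measures that converge to $\gamma$. It therefore tends to $0$ in probability.

The permutation is $\mathcal F_0$-measurable, so the relabelled $W^i$ still form a Brownian motion. Drive particle $i$ by $W^i$ and $u^i$. Then $c_N(u)=c$.

Let $\Theta$ be any subsequential limit in Proposition 10. Almost surely, the following hold under $\Theta$:

* $(X,\dot U,W)$ is admissible, and $X_0=\bar X_0$.
* $(\bar X,\dot U,W)$ has the law of the given triple, by the law of large numbers. In particular it is regular.

Proposition 7 gives $X=\bar X$. So every limit of $L_N^u$ equals $Q$. ∎

## 5. Proofs of the main results

*Proof of Theorem 1.* We first show that the values of the control problems converge:

$$\lim_{N\to\infty}\mathcal V_N(\Phi)=\inf_Q\{I(Q)+\Phi(Q)\}\qquad\text{for all }\Phi\in C_b(\mathcal P(\mathcal C)). \tag{17}$$

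Choose $1/N$-optimal controls in (15). Their costs are at most $2\|\Phi\|_\infty+1$. Apply Proposition 10 along a subsequence realizing the lower limit, and let $Q$ be the random $X$-marginal of $\Theta$. Then

$$\liminf_N\mathcal V_N(\Phi)\ge\mathbb E\Big[\Big\langle\Theta,\frac12\int_0^T|\dot U|^2\Big\rangle+\Phi(Q)\Big]\ge\inf(I+\Phi).$$

Conversely, Proposition 11 gives $\limsup_N\mathcal V_N(\Phi)\le c+\Phi(Q)$ for every regular triple with path law $Q$ and cost $c$. Proposition 6 extends this to every admissible triple. This proves (17).

Next we show that the sublevel sets of $I$ are compact. Suppose $I(Q_k)\le c$ for all $k$. By Propositions 6 and 11, there are $N_k\to\infty$ and controls of cost at most $c+1/k$ such that the bounded-Lipschitz distance from $L^u_{N_k}$ to $Q_k$ tends to $0$ in probability.

By Proposition 10, along a subsequence $L_{N_k}^u$ converges in law to the $X$-marginal $Q$ of some $\Theta$. The deterministic measures $Q_k$ then converge in law to $Q$ as well. Hence $Q$ is deterministic and $Q_k\to Q$. By (16), $I(Q)\le c$.

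Identity (17) is the Laplace principle. For a rate function with compact sublevel sets on a Polish space, it is equivalent to the LDP [DE, Theorems 1.2.1 and 1.2.3]. ∎

*Proof of Corollary 2.* The map from a path law to its curve of marginals is continuous. By the contraction principle, it suffices to show that the infimum of the cost over admissible triples with marginals $(\mu_t)$ equals $J(\mu)$.

Given such a triple, put $v_t(x)=\mathbb E[u_t\mid X_t=x]$. By Itô's formula, $v$ satisfies the equation in the definition of $J$. By Jensen's inequality, its cost is no larger than that of $u$.

Conversely, let $\mu$ be admissible and let $v$ satisfy that equation with finite cost. The superposition principle [Tr, Theorem 2.5] applies to any weakly continuous probability solution of $\partial_t\mu+\operatorname{div}(b\mu)=\frac12\Delta\mu$ with $b\in L^1(d\mu_t\,dt)$. It states that such a solution is the curve of marginals of a weak solution of $dX=b_t(X_t)\,dt+dW$.

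Take $b=E+v$, which is square integrable by (2). We obtain an admissible triple with $u_t=v_t(X_t)$ and the same cost. ∎
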